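# The Eliashberg–Thurston theorem in the $C^\infty$ topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth positive confoliation of a closed oriented 3-manifold, other than the foliation of $S^2\times S^1$ by spheres, is a $C^\infty$ limit of contact structures. The hardest case leads to a problem in one-dimensional dynamics, which we also solve: every smooth action of $\mathbb Z^d$ on the circle with an irrational rotation number is a $C^\infty$ limit of actions smoothly conjugate to rotations. It follows that smooth codimension-one foliations without holonomy are $C^\infty$ limits of fibrations, and that the space of smooth $\mathbb Z^d$-actions on the circle is connected.

## 1. Introduction

Throughout, "smooth" means $C^\infty$, manifolds are connected, plane fields and foliations are cooriented, and diffeomorphisms of the circle preserve orientation.

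A plane field $\xi=\ker\alpha$ on an oriented 3-manifold is a *positive confoliation* if $\alpha\wedge d\alpha\ge0$. Eliashberg and Thurston [ET, Theorem 2.4.1] proved that every $C^2$ confoliation of a closed manifold, except the foliation of $S^2\times S^1$ by spheres, is a $C^0$ limit of contact structures. Bowden [Bo] and Kazez–Roberts [KR] extended this to $C^0$ foliations.

The contact condition involves first derivatives, but these theorems control no derivatives of the approximation, even when $\xi$ is smooth. Smooth approximation was known under additional hypotheses, notably:

* when every point can be joined to the contact region by a Legendrian curve [Al], [ET, Proposition 2.8.1];
* for foliations with enough linear holonomy [ET, Proposition 2.9.2];
* for foliations without invariant transverse measures [Z].

Vogel [V1, Introduction] reports an announcement by Etnyre of a $C^k$ approximation theorem for foliations. To my knowledge no proof has appeared, and the recent survey [Ma] records the general theorem only in the $C^0$ topology.

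**Theorem A.** *Let $\xi$ be a smooth positive confoliation of a closed oriented 3-manifold, other than the foliation of $S^2\times S^1$ by spheres. Then $\xi$ is a $C^\infty$ limit of positive contact structures.*

The exception is necessary [ET], so this determines the $C^\infty$ closure of the space of contact structures. For a foliation, reversing the orientation gives negative contact approximations as well. Approximation cannot be replaced by deformation, because linear foliations of $T^3$ without closed leaves admit no contact deformation [V2, Corollary 9.11].

There are two obstacles. One is closed leaves whose holonomy is infinitely tangent to the identity. The other is foliations without holonomy, such as the suspension of two commuting circle diffeomorphisms. For the latter we prove the following.

**Theorem B.** *Let $f_1,\dots,f_d$ be commuting smooth diffeomorphisms of the circle, at least one of which has irrational rotation number. Let $R_i$ be the rotation with the same rotation number as $f_i$. There are smooth diffeomorphisms $h_n$ such that $h_n^{-1}R_ih_n\to f_i$ in $C^\infty$ for every $i$.*

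For $d=1$ this is a theorem of Yoccoz [Y2]. Under a simultaneous Diophantine condition the action is itself smoothly linearizable, by Fayad and Khanin [FK]. Benhenda [Be] proved Theorem B for pairs when one rotation number lies in a certain Baire-dense set. The general case is posed as an open problem in [BE, §1.3].

**Corollary C.** *A smooth codimension-one foliation without holonomy of a closed manifold, of any dimension, is a $C^\infty$ limit of fibrations over the circle. In particular, no smooth foliation of $T^3$ by planes is structurally stable, even under $C^\infty$-small perturbations.*

The $C^0$ approximation is classical [Sa, Ti, ET]. The last sentence answers a question of Rosenberg and Roussarie [RR] in the smooth category; see also [BE, Question 1].

**Corollary D.** *For every $d$, the space of smooth actions of $\mathbb Z^d$ on the circle is connected in the $C^\infty$ topology.*

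Bonatti and Eynard-Bontemps [BE] proved this for the subspace of actions with no free $\mathbb Z^2$-subaction. For the whole space, connectedness results were known in the $C^1$ and $C^{1+\mathrm{ac}}$ topologies [Na, EN].

**The method.** At a small scale of the invariant measure, the circle is divided into cells whose Euclidean lengths may be wildly different. To perturb the action by a $C^k$-small amount, we must linearize it on each cell up to an error bounded by a high power of *that cell's* length. We choose a threshold $\tau$ adapted to the whole action. One group element then provides a coordinate whose error is a high power of $\tau$, which suffices on the longer cells. On the shorter cells, the choice of $\tau$ forces every close return to be almost the identity. There we correct the coordinate by transporting it along spanning trees.

Sections 2–4 prove Theorem B and its corollaries. Sections 5 and 6 prove Theorem A. The two parts use independent notation.

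## 2. Distortion along paths

Lift the $f_i$ to commuting diffeomorphisms of $\mathbb R$. Let $\Gamma$ be the abelian group generated by these lifts and by $T(x)=x+1$. Suppose that $f=f_1$ has irrational translation number $\alpha$. By Denjoy's theorem there is an increasing homeomorphism $\theta$ of $\mathbb R$ with
$$\theta\circ g=\theta+\rho(g)\qquad(g\in\Gamma),$$
where $\rho$ is the translation number.

The letters $C,c$ denote positive constants. They depend only on the action and on fixed parameters, such as orders of derivatives. They never depend on the index $n$ below, on a point, or on a path. We write $X\asymp Y$ for $cY\le X\le CY$.

Let $p_n/q_n$, $n\ge1$, be the convergents of $\alpha$, and put $\alpha_n=|q_n\alpha-p_n|$. Let $F_n=(T^{-p_n}f^{q_n})^{\pm1}$, with the sign chosen so that $\rho(F_n)=\alpha_n$. Put
$$m_n(x)=F_n(x)-x,\qquad I_n(x)=[F_n^{-1}x,F_nx].$$
The functions $m_n$ are positive and periodic, and decrease uniformly to $0$. Denjoy's inequality gives $F_n'\asymp1$. Hence $m_n\asymp m_n(x)$ on $I_n(x)$.

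The points $j\alpha$, $0\le j<q_{n+1}$, cut the circle into arcs with lengths between $\alpha_n$ and $2\alpha_n$. So the intervals $f^{\pm j}[x,F_nx]$ have disjoint interiors modulo $1$, and
$$\sum_{0\le j<q_{n+1}}m_n(f^{\pm j}x)\le1.\tag{2.1}$$
The usual bounded distortion estimate now gives $\sum_{j<q_{n+1}}(f^{\pm j})'(x)\le C/m_n(x)$. The chain rule for $g''/g'$ then gives $|m_{n+1}''|\le C/m_n$. Apply Taylor's formula to the positive function $m_{n+1}$ at the points $x\pm c\sqrt{m_n(x)m_{n+1}(x)}$. This yields the Glaeser-type inequality
$$\big|(\sqrt{m_{n+1}})'\big|\le C/\sqrt{m_n}.\tag{2.2}$$

Let $S=\{f_1^{\pm1},\dots,f_d^{\pm1}\}$. A *path from $x$* is a sequence $s_1,\dots,s_\nu\in S$ together with the points
$$x_j=g_jx,\qquad g_j=s_j\cdots s_1,\qquad 0\le j\le\nu.$$
It *represents* each of the elements $T^pg_\nu$, $p\in\mathbb Z$. Its *energy at level $n$* is
$$E=\sum_{j=0}^{\nu}m_n(x_j)^2.$$

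For a diffeomorphism $g$, the quantity
$$\log\frac{g'(a)g'(b)(b-a)^2}{(g(b)-g(a))^2}$$
is additive under composition. For $g\in S$ it is $O(|b-a|^2)$, being smooth, symmetric and zero on the diagonal. Therefore, for an interval $J$,
$$\sum_{i<j}|g_iJ|^2\le C\quad\Longrightarrow\quad g_j'(a)g_j'(b)\asymp\Big(\frac{g_j(b)-g_j(a)}{b-a}\Big)^2\quad(a,b\in J).\tag{2.3}$$
Apply this to the three pairs among $F_n^{-1}x,\ x,\ F_nx$, using $g_iI_n(x)=I_n(x_i)$. We obtain
$$\sum_{i<j}m_n(x_i)^2\le1\quad\Longrightarrow\quad g_j'(x)\asymp\frac{m_n(x_j)}{m_n(x)}.\tag{2.4}$$

The next lemma is a local version, for arbitrary paths, of the Schwarzian derivative estimates of Yoccoz [Y1].

**Lemma 2.1.** *There is $E_0>0$ with the following property. Consider a path from $x$ with energy $E\le E_0$ at level $n$. Put $r=m_n(x)$ and $D=E^{-1/12}$. Then the maps*
$$G_j(t)=\frac{g_j(x+Drt)-x_j}{Dr\,g_j'(x)}$$
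*satisfy $G_j'\asymp1$ and $|G_j^{(i)}|\le C_i$ on $[-1,1]$, for every $i$.*

*Proof.* Let $J=[x-2Dr,x+2Dr]$. We first show that $\sum_j|g_jJ|^2\le1$.

Fix a large constant $C_0$, and let $p$ be the least index with $m_p(x)\le C_0D^2r$. Then $p\le n$, so $m_p(x)\ge r$. Also $p\ge2$, because $D^2r\le E^{1/3}$ is small. Since $m_{p-1}(x)>C_0D^2r$, we have $J\subset I_{p-1}(x)$, and (2.2) gives $m_p\ge r/4$ on $J$. Hence $\theta(J)$ has length at most $CD\alpha_p$. It follows that, for every $j$,
$$g_jJ\subset I_{p-1}(x_j),\qquad|\theta(g_jJ)|\le CD\alpha_p.$$

On $g_jJ$ consider $\varphi=\sqrt{m_{p-1}(x_j)/m_p}$. We have $\varphi\ge c$, and $|\varphi'|\le C/m_p$ by (2.2). So $\varphi$ varies by at most $C$ on a subinterval of $\theta$-length at most $\alpha_p$. For $y\in g_jJ$ this gives
$$\varphi(x_j)\le\varphi(y)+CD\le CD\varphi(y).$$
Thus $m_p(y)\le CD^2m_p(x_j)$, and consequently $|g_jJ|\le CD^3m_p(x_j)$.

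Next, $m_p(x_j)\le CD^2m_n(x_j)$, by induction on $j$. Indeed, the inequalities for $i<j$ give $\sum_{i<j}m_p(x_i)^2\le C^2D^4E\le1$. So (2.4) applies at both levels $p$ and $n$, and gives the inequality for $j$ with a constant independent of $j$. We conclude that
$$\sum_j|g_jJ|^2\le CD^{10}E\le1.$$

Put $U=(g_j')^{-1/2}$. By (2.3), $g_j(b)-g_j(a)\asymp(b-a)/(U(a)U(b))$ for $a<b$ in $J$. Hence, for $a<y<b$,
$$(b-a)U(y)\asymp(b-y)U(a)+(y-a)U(b).$$
Taking $a,b$ to be the endpoints of $J$ shows that $G_j'\asymp1$ on $[-1,1]$.

Finally, put $\lambda_i=Dr\,g_i'(x)$. By (2.4), $\sum\lambda_i^2\le CD^2E\le1$. The chain rule for the Schwarzian derivative $\mathcal S$ reads
$$\mathcal SG_j=\sum_{i<j}\lambda_i^2\,(\mathcal Ss_{i+1})(x_i+\lambda_iG_i)\,(G_i')^2.$$
Moreover $V=(G_j')^{-1/2}$ solves $V''=-\frac12(\mathcal SG_j)V$. So a uniform $C^l$ bound on all the $G_i$ gives a uniform $C^{l-1}$ bound on $\mathcal SG_j$, and then a uniform $C^{l+2}$ bound on $G_j$. Induction from $l=1$ finishes the proof. ∎

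## 3. Proof of Theorem B

Fix $k\ge1$, and put
$$P=36(k+2),\qquad N=P+34k,\qquad\kappa=2(P+k).$$
For each large $n$ we construct a conjugate of the action by rotations. It will converge to the given action in $C^k$ as $n\to\infty$. Since $k$ is arbitrary, this proves the theorem. All statements in this section are for sufficiently large $n$.

### 3.1. Rescaling

Write $m=m_n$ and $F=F_n$. Energies are taken at level $n$. Put
$$\mu=\max m,\qquad\Lambda=\mu^{-1/30},\qquad\ell=\Lambda m,\qquad A_x(t)=x+\ell(x)t,$$
$$\Theta=\frac{\theta}{\Lambda\alpha_n},\qquad\varrho=\frac{\rho}{\Lambda\alpha_n}.$$
Since $\alpha_n\le\mu$, the $\Theta$-length of the circle tends to infinity.

Call a path *controlled* if $E\le\mu$. Paths of length one are controlled. By (2.1), so are the paths $f^{\pm j}$ with $0\le j<q_{n+1}$. In particular, $F$ is represented by a controlled path from every point.

Lemma 2.1 therefore gives $|m''(y)|\le C\mu^{1/12}/m(x)$ for $|y-x|\le\mu^{-1/12}m(x)$. Since $m$ is positive at $x\pm\mu^{-1/24}m(x)$, Taylor's formula gives $|m'|\le C\mu^{1/24}=o(1/\Lambda)$. Consequently, for fixed $R$, uniformly in $x$, $|t|\le R$ and $|j|\le R\Lambda$,
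$$\frac{m(A_xt)}{m(x)}\to1,\qquad(F^j)'\to1,\qquad\Theta(A_xt)-\Theta(x)\to t.\tag{3.1}$$
For the last limit, note that $F$ advances $\Theta$ by $1/\Lambda$, and advances $t$ by $(1+o(1))/\Lambda$.

Let $g$ be represented by a controlled path from $x$, and put $\hat g=A_{gx}^{-1}gA_x$. We have $\Lambda E^{1/12}\le E^{1/20}$. So Lemma 2.1 and (2.4) give
$$|\hat g^{(i)}|\le C_iE^{(i-1)/20}\quad\text{on }[-R,R],\qquad i\ge1.\tag{3.2}$$
Since $g$ commutes with $F$, the map $\hat g$ fixes $0$ and $1/\Lambda$. Hence $\hat g\to\mathrm{id}$ in $C^\infty$ on bounded intervals, uniformly over controlled paths.

### 3.2. Close returns and the threshold

**Lemma 3.1.** *Let $g$ be represented by a controlled path from $x$ of energy $E$, and suppose that $\beta=|\varrho(g)|\le1$. Put $v=A_x^{-1}gA_x-\mathrm{id}$. For fixed $R$ and $i$,*
$$\|v\|_{C^i[-R,R]}\le C(\beta+E^{\kappa+1}).$$
*If $\beta\ge E^\kappa$, then also $|v|\asymp\beta$ on $[-R,R]$.*

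*Proof.* If $\beta=0$ then $g=\mathrm{id}$. So assume $\beta>0$, and take $R\ge3$. By (3.2), $v$ is within $CE^{\kappa+1}$, in $C^i[-R,R]$, of its Taylor polynomial of degree $20(\kappa+1)$.

Let $t_0$ minimize $|v|$ on $[-R,R]$, and put $y=A_xt_0$. By commutativity and (3.1),
$$|gF^jy-F^jy|=|F^jgy-F^jy|\le2|gy-y|\qquad(|j|\le3R\Lambda).$$
So $|v|\le2\min|v|$ on a $(2/\Lambda)$-dense subset of $[-R,R]$. A polynomial of bounded degree is controlled by its values on such a set. Therefore
$$\|v\|_{C^i[-R,R]}\le C(\min|v|+E^{\kappa+1}).$$

For $j=\lceil1/\beta\rceil$ we have $1\le|\varrho(g^j)|\le2$. By (3.1), $g^jx=A_xt$ with $1/2\le|t|\le3$. The orbit of $x$ is monotone, so $\min|v|\le3\beta$ and $\max|v|\ge\beta/4$. Both assertions follow, the second because $E\to0$. ∎

Consider pairs consisting of a controlled path, from any point, and an element $g$ that it represents. Call such a pair *essential* if $E^\kappa\le|\varrho(g)|\le1$. Define
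$$\tau=\inf_{\text{essential pairs}}\max\big(|\varrho(g)|,\,E^{1/30}\big).$$
The element $F$ gives an essential pair, and every energy is at least $\min m^2$. Hence
$$0<\tau\le\mu^{1/30}.$$
The definition of $\tau$ has the following consequence.

> **Gap property.** If a path of energy $E<\tau^{30}$ represents an element $g$ with $|\varrho(g)|<\tau$, then $|\varrho(g)|<E^\kappa$.

### 3.3. A first coordinate

For a function $\varphi$ defined near $x$, put
$$|\varphi|_x=\max_{0\le i\le k+1}\ell(x)^i|\varphi^{(i)}(x)|.$$

**Lemma 3.2.** *There is a smooth diffeomorphism $u$ of $\mathbb R$ with the following properties.*

1. *The function $u-\Theta$ is periodic, and $|u-\Theta|\le2\tau$.*
2. *We have $\ell u'\asymp1$, and $\ell^i|u^{(i)}|\le C$ for $1\le i\le k+2$.*
3. *If $g$ is represented by a controlled path from $x$, and $|\Theta(y)-\Theta(x)|\le10$, then $|u\circ g-u-\varrho(g)|_y\le C\tau^N$.*

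*Proof.* Choose an essential pair, with starting point $x_*$ and element $b$, such that $\beta=|\varrho(b)|\le2\tau$. Lemma 3.1 describes $b$ in the chart $A_{x_*}$.

Every point $y$ is within $\Theta$-distance $2/\Lambda$ of some $T^pf^jx_*$ with $0\le j<q_{n+1}$. The map $T^pf^j$ commutes with $b$. In the charts $A_{x_*}$ and $A_y$ it is $C^\infty$-close to the identity. So, for *every* $y$, on bounded intervals,
$$A_y^{-1}bA_y=\mathrm{id}+v_y,\qquad|v_y|\asymp\beta,\qquad\|v_y\|_{C^i}\le C_i\beta.\tag{3.3}$$
These estimates pass to $b^{-1}$, so we may assume $\varrho(b)=\beta$.

We interpolate $\Theta$ along each orbit of $b$. Put $q=N+k+1$. Fix $\psi\in C_c^\infty(-1,1)$ with $\sum_j\psi(t-j)=1$. To a sequence $(z_j)_{j\in\mathbb Z}$ associate the function
$$z(t)=\sum_j\psi(t-j)Q_j(t),$$
where $Q_j$ is the polynomial of degree at most $q$ that interpolates the sequence at $j,\dots,j+q$. Then $z(j)=z_j$. This operation is linear and local, commutes with shifts, and reproduces polynomials of degree at most $q$. Write $\Delta$ for the forward difference. Subtracting a Newton interpolation polynomial gives
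$$|z^{(i)}(t)|\le C\max|\Delta^iz_j|\quad(1\le i\le q),\qquad z'(t)=\Delta z_{\lfloor t\rfloor}+O(\max|\Delta^2z_j|),$$
where the maxima are over $|j-t|\le q+1$.

For $\sigma\in\mathbb R$, apply this to the $b$-orbit $z_j=\Theta^{-1}(\sigma+j\beta)$. By (3.3), the operator $\varphi\mapsto\varphi\circ(\mathrm{id}+v_y)-\varphi$ has norm $O(\beta)$ from $C^{i+1}$ to $C^i$. Hence
$$\Delta z_j\asymp\beta\,\ell(z_j),\qquad|\Delta^iz_j|\le C\beta^i\ell(z_j).$$
So $t\mapsto z((t-\sigma)/\beta)$ is a diffeomorphism. Let $u_\sigma$ be its inverse. It satisfies the bounds in (2) up to order $q$. It agrees with $\Theta$ on $\Theta^{-1}(\sigma+\beta\mathbb Z)$, so $|u_\sigma-\Theta|\le\beta$. It depends continuously on $\sigma$ in the $C^\infty$ topology on compact sets, and
$$u_{\sigma+\beta}=u_\sigma,\qquad u_{\sigma+\varrho(T)}\circ T=u_\sigma+\varrho(T).$$
Therefore $u=\beta^{-1}\int_0^\beta u_\sigma\,d\sigma$ satisfies (1) and (2).

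For $g$ as in (3), the function $u_{\sigma+\varrho(g)}\circ g-u_\sigma-\varrho(g)$ vanishes on $\Theta^{-1}(\sigma+\beta\mathbb Z)$. In the chart $A_x$ it is bounded in $C^q$ on bounded intervals, and its zeros are $C\beta$-dense. By Rolle's theorem its $C^{k+1}$ norm is $O(\beta^{q-k-1})=O(\tau^N)$. Averaging over $\sigma$ proves (3). ∎

The error $\tau^N$ is small enough wherever $m\ge\tau^{34}$. It remains to correct $u$ where $m$ is smaller.

### 3.4. Trees

Give $\mathbb R/\mathbb Z$ the metric $\operatorname{dist}$ induced by $\Theta$. The group $\Gamma$ acts by isometries. We have $m(sx)\asymp m(x)$ for $s\in S$, and $m(y)\asymp m(x)$ when $\operatorname{dist}(x,y)$ is bounded.

If $X$ is a $\tau$-separated set, the arcs $[x,Fx]$, $x\in X$, have multiplicity at most $2/\tau$. Hence
$$\sum_{x\in X}m(x)\le2/\tau.\tag{3.4}$$

Given a point of the circle, called the *root*, we grow a tree by a version of Prim's algorithm. Initially the root is the only vertex. A *move* is a pair $(v,s)$, with $v$ a vertex and $s\in S$, such that

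* $m(v)\le\tau^{32}$, and
* $sv$ is at distance at least $\tau$ from all current vertices.

As long as a move exists, choose one with $m(v)$ minimal. Add the vertex $sv$ and an edge from $v$ to $sv$ of *weight* $m(v)$. The vertices are $\tau$-separated, so the process stops. Both ends of an edge of weight $w$ satisfy $m\le Cw$.

**Lemma 3.3.** *Let $v$ be a vertex with $m(v)\le\tau^{32}$, and let $s\in S$. There is exactly one vertex $s*v$ of the tree with $\operatorname{dist}(sv,s*v)<\tau$.*

*Suppose moreover that $m(v)\le\tau^{33}$. Then $s^{-1}*(s*v)=v$. The path that follows the tree from $v$ to $s*v$ and then applies $s^{-1}$ represents an element $\gamma$ with*
$$|\varrho(\gamma)|=\operatorname{dist}(sv,s*v)\le m(v)^{\kappa/2},\qquad A_v^{-1}\gamma A_v=\mathrm{id}+O(m(v)^{\kappa/2}).$$
*The last estimate holds in $C^{k+1}$ on bounded intervals.*

*Proof.* Since the process has stopped, some vertex $v'$ satisfies $\operatorname{dist}(sv,v')<\tau$. Follow the tree from $v$ to $v'$ and apply $s^{-1}$. By (3.4), this path has energy $E\le C\tau^{31}<\tau^{30}$. It represents an element $\gamma$ with $|\varrho(\gamma)|=\operatorname{dist}(sv,v')$. The gap property gives $|\varrho(\gamma)|<E^\kappa<\tau/2$. So $v'$ is unique.

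Now let $m(v)\le\tau^{33}$. Then $m(v')\le\tau^{32}$, and uniqueness gives $s^{-1}*v'=v$. We show that all edges between $v$ and $v'$ have weight at most $Cm(v)$.

Number the vertices $v_0,v_1,\dots$ in order of creation. Let $w_j$ be the weight of the edge created with $v_j$. We claim that, for $i<j$, every edge between $v_i$ and $v_j$ has weight at most $\max(w_{i+1},\dots,w_j)$.

Use induction on $j$, and let $v_p$ be the parent of $v_j$. The case $p=i$ is clear. If $p>i$, apply the induction hypothesis to $(i,p)$. If $p<i$, the move creating $v_j$ was available at the steps $p+1,\dots,i$. So $w_{p+1},\dots,w_i\le w_j$, and we apply the induction hypothesis to $(p,i)$. This proves the claim.

If $v\ne v'$, write $\{v,v'\}=\{v_i,v_j\}$ with $i<j$. For the appropriate sign, $v_j$ is the only vertex at distance less than $\tau$ from $s^{\pm1}v_i$. So the move $(v_i,s^{\pm1})$ was available at the steps $i+1,\dots,j$. Hence $w_{i+1},\dots,w_j\le m(v_i)\le Cm(v)$, as required.

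By (3.4), we now have $E\le Cm(v)/\tau\le m(v)^{1/2}$. The estimates follow from $|\varrho(\gamma)|<E^\kappa$ and Lemma 3.1. ∎

**Lemma 3.4.** *There is a finite family of such trees for which every point is within $3\tau$ of a vertex, and every arc of length $10$ contains at most $C\tau^{-36}$ vertices. Vertices of different trees are counted separately.*

*Proof.* Each tree is grown independently of the others. First take as roots a maximal $\tau$-separated subset of $\{m\ge\tau^{34}\}$. By (3.4) there are at most $2\tau^{-35}$ of these *initial* roots. Their trees contribute at most $C\tau^{-36}$ vertices to an arc of length $10$.

Then, as long as some point is at distance at least $3\tau$ from all existing vertices, grow a tree from it. This process stops. It suffices to show that each vertex of such an additional tree is at distance at least $\tau$ from all vertices of earlier trees.

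Suppose not. Follow the additional tree from its root, along $y_0,\dots,y_\nu$, until the first vertex $y_\nu$ at distance less than $\tau$ from a vertex $v_\nu$ of an earlier tree. By maximality of the set of initial roots, $m(y_j)<\tau^{34}$ for $j<\nu$. Also $m(y_\nu)\le C\tau^{34}$.

Write $y_{j-1}=s_jy_j$, and define $v_{j-1}=s_j*v_j$ in the earlier tree, by descending induction. As long as $\operatorname{dist}(v_j,y_j)\le2\tau$, we have $m(v_j)\le Cm(y_j)\le\tau^{33}$. So Lemma 3.3 applies, and the distance increases by at most $Cm(y_j)^2$ at this step. By (3.4), the total increase is at most $C\tau^{33}<\tau$. Thus the induction reaches $j=0$, with $\operatorname{dist}(v_0,y_0)<2\tau$. This contradicts the choice of $y_0$. ∎

### 3.5. Correcting the coordinate

Fix a smooth $\chi:\mathbb R\to[0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$.

Let $v$ be a vertex of one of the trees of Lemma 3.4, with root $o$. Lift $v$ and $o$ to $\mathbb R$. Let $g_v$ be the element with $g_vv=o$ represented by the tree path from $v$ to $o$. This path is controlled, by (3.4). Near $v$ define
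$$\chi_v=\chi(u\circ g_v-u(o)),\qquad U_v=u\circ g_v-\varrho(g_v),\qquad w_v=U_v-u.$$
The functions $\chi_v$ and $w_v$ descend to an arc of the circle around $v$, independently of the lifts. The function $\chi_v$ is supported within distance $2$ of $v$, and equals $1$ within distance $1/4$. By Lemma 3.2, $|\chi_v|_x\le C$ and $|w_v|_x\le C\tau^N$ whenever $\operatorname{dist}(x,v)\le10$.

Summing over all vertices of all the trees, put
$$Z=\sum\chi_v,\qquad W=\sum\chi_vw_v,\qquad\tilde u=u+W/Z.$$
Lemma 3.4 gives $Z\ge1$ and $|Z|_x\le C\tau^{-36}$. Hence
$$|1/Z|_x\le C\tau^{-36(k+1)},\qquad|W/Z|_x\le C\tau^{N-P}=C\tau^{34k}.\tag{3.5}$$
So $\tilde u$ is a diffeomorphism, with $\ell\tilde u'\asymp1$ and $\ell^i|\tilde u^{(i)}|\le C$ for $1\le i\le k+1$.

For $s\in S$, put $e_s=\tilde u\circ s-\tilde u-\varrho(s)$. We claim that
$$|e_s|_x\le Cm(x)^k\qquad\text{for all }x.\tag{3.6}$$
If $m(x)\ge\tau^{34}$, this follows from Lemma 3.2(3) and (3.5).

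Suppose that $m(x)<\tau^{34}$. Lemma 3.3 applies to every vertex $v$ within distance $3$ of $x$. On these vertices the map $v\mapsto v'=s*v$ is injective, and its image contains all vertices within distance $2$ of $sx$.

Lift $v'$ near $sv$. The element in Lemma 3.3 is then $\gamma=s^{-1}g_{v'}^{-1}g_v$. Therefore
$$\chi_{v'}\circ s=\chi_v\circ\gamma^{-1},\qquad U_{v'}\circ s-\varrho(s)=U_v\circ\gamma^{-1}+\varrho(\gamma).$$
The right sides differ from $\chi_v$ and $U_v$ by $O(m(x)^{\kappa/2})$ in the norm $|\cdot|_x$. Near $x$, put
$$Z_s=Z\circ s,\qquad W_s=\sum_{v'}(\chi_{v'}\circ s)\big(U_{v'}\circ s-\varrho(s)-u\big).$$
Summing over $v$ gives
$$|Z_s-Z|_x+|W_s-W|_x\le C\tau^{-36}m(x)^{\kappa/2}.$$
Moreover
$$e_s=\frac{W_s}{Z_s}-\frac WZ=\frac{(W_s-W)-(W/Z)(Z_s-Z)}{Z_s}.$$
By (3.5), $|e_s|_x\le C\tau^{-P}m(x)^{\kappa/2}$. Since $m(x)\le\tau$ and $\kappa/2=P+k$, this proves (3.6).

The diffeomorphism $h=\Lambda\alpha_n\tilde u$ commutes with $T$. Put
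$$\tilde s=h^{-1}\circ(h+\rho(s))=\tilde u^{-1}\circ(\tilde u\circ s-e_s).$$
By (3.6) and the bounds on $\tilde u$, the maps $\tilde s$ and $s$ differ by $O(m(x)^k)$ in $C^k$ when written in the charts $A_x$ and $A_{sx}$. Since $m\le\ell\le1$, we get
$$|\tilde s^{(i)}(x)-s^{(i)}(x)|\le C\ell(x)^{1-i}m(x)^k\le C\ell(x)\le C\mu^{29/30}\qquad(0\le i\le k).$$
This tends to $0$ as $n\to\infty$, and Theorem B is proved. ∎

## 4. Proofs of the corollaries

*Proof of Corollary C.* Let $\mathcal F$ be a smooth foliation without holonomy on a closed manifold $M$. We use the classical structure theorem [No, Sa, Im]. The lift of $\mathcal F$ to the universal cover consists of the fibres of a smooth submersion $\Pi:\widetilde M\to\mathbb R$. This map is equivariant for a homomorphism $\phi:\pi_1M\to\mathrm{Diff}^\infty_+(\mathbb R)$, whose image is abelian and acts freely.

If the image is cyclic, $\mathcal F$ is a fibration. Otherwise, choose the coordinate on $\mathbb R$ so that the image contains $T$. The translation number is injective on this finitely generated, non-cyclic group, so it takes an irrational value. Theorem B gives diffeomorphisms $h_n$ such that, for each $\gamma\in\pi_1M$,
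$$\phi_n(\gamma):=h_n^{-1}\circ\big(h_n+\rho(\phi(\gamma))\big)\longrightarrow\phi(\gamma)\quad\text{in }C^\infty.$$

We now use an explicit form of the Ehresmann–Thurston principle. Choose a smooth compactly supported function $\lambda\ge0$ on $\widetilde M$ with $\sum_\gamma\lambda(\gamma x)=1$. Let $\Pi_n(x)$ be the solution $y$ of
$$\sum_\gamma\lambda(\gamma x)\big(\phi_n(\gamma)(y)-\Pi(\gamma x)\big)=0.$$
The left side is an increasing diffeomorphism in $y$, so the solution is unique and smooth in $x$. Uniqueness implies that $\Pi_n$ is $\phi_n$-equivariant. The implicit function theorem gives $\Pi_n\to\Pi$ in $C^\infty$ on compact sets.

For large $n$, the form $d(h_n\circ\Pi_n)$ therefore descends to a nonsingular closed form on $M$. Its kernel is $\ker d\Pi_n$, which tends to $T\mathcal F$ in $C^\infty$. Following Tischler [Ti], approximate each of these forms by closed forms with rational periods. These define fibrations.

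Finally, a foliation by planes has no holonomy and is not conjugate to a fibration with compact fibres. This gives the last assertion. ∎

*Proof of Corollary D.* We show that the path component of the trivial action is dense. Actions with only rational rotation numbers lie in its closure by [BE, Theorem B]. Every smooth conjugate of an action by rotations lies in this component. Our Theorem B covers the remaining actions. ∎

## 5. Confoliations without flat closed leaves

Let $\xi$ be a smooth positive confoliation of a closed oriented 3-manifold $M$. Its *fully foliated set* $N(\xi)$ consists of the points that cannot be joined to the contact region by a Legendrian curve. It is compact, and it is a union of complete integral surfaces, which we call the *leaves* of $\xi$. We use the following known results.

* **(F1)** If $N(\xi)=\emptyset$, then $\xi$ is a $C^\infty$ limit of positive contact structures ([ET, Proposition 2.8.1], [Al]).
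* **(F2)** If $\xi$ has a sphere leaf, it is the foliation of $S^2\times S^1$ by spheres ([ET, Proposition 1.3.9]).
* **(F3)** A minimal set of $N(\xi)$ is a closed leaf, an exceptional minimal set, or $M$. An exceptional minimal set contains a loop with nontrivial linear holonomy ([Sa], [ET, Proposition 1.2.13]). If $M$ is minimal, then $\xi$ is a foliation, and it either has no holonomy or has such a loop (Ghys; see [ET, §1.2]).

Note that if $\xi'=\xi$ outside a set $O$, then every leaf of $\xi'$ that misses $O$ is a leaf of $\xi$.

Let $L$ be an oriented surface. On $L\times I$, with $\partial_z$ transverse to $\xi$, write $\xi=\ker\alpha$ with $\alpha=dz+a$, where $a=a_z$ is a family of 1-forms on $L$. For such families, $d$ denotes the differential on $L$, and a dot denotes the derivative in the interval variable. Then
$$\alpha\wedge d\alpha=dz\wedge K(a),\qquad K(a)=da+\dot a\wedge a.$$
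We choose orientations so that the confoliation condition is $K(a)\ge0$. We have
$$K(a+b)=K(a)+db+\dot b\wedge a+\dot a\wedge b+\dot b\wedge b.\tag{5.1}$$

Suppose that $L=\{z=0\}$ is an integral surface, and that $a=z^pa_*+O(z^{p+1})$ with $p\ge1$. Then $K(a)=z^p\,da_*+O(z^{p+1})$. It follows that $da_*=0$ if $p=1$. By Stokes' theorem, it also follows for every $p$ if $L$ is closed.

The periods of $a_*$ give the term of order $p$ in the holonomy. For a function $\varphi$ on $L$, the coordinate change $z\mapsto z+z^p\varphi$ (or $z\mapsto e^\varphi z$ if $p=1$) replaces $a_*$ by $a_*-d\varphi$.

Call a closed leaf *flat* if, for every $p$, there are such coordinates with $a=O(z^p)$. This depends only on the infinite jet of $\xi$ along the leaf. The preceding remarks give a dichotomy.

* For a flat leaf, all holonomy is infinitely tangent to the identity. In any coordinates, a leading term $a_*$ is exact.
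* For a closed leaf that is not flat, there are coordinates with a leading term $a_*$ that is closed and not exact.

The next proof is a variant of the perturbation in [ET, Proposition 2.6.1].

**Proposition 5.1.** *Suppose that $\xi$ has no flat closed leaf and is not a minimal foliation without holonomy. Then $\xi$ is a $C^\infty$ limit of positive contact structures.*

*Proof.* Let $X$ be a minimal set. The homology of an oriented surface is generated by simple closed curves. So (F3) and the dichotomy provide a simple closed curve $\gamma$, in a leaf of $X$, on which the leading term has nonzero period. After a coordinate change, a neighbourhood of $\gamma$ has coordinates $(x,y,z)$, with $x\in S^1$ and $dx\wedge dy>0$, such that $a=0$ on $\{z=0\}$ and
$$a(\partial_x)=z^p(c+O(z)),\qquad c>0.$$
Here $p=1$, unless $X$ is a closed leaf with trivial linear holonomy.

The holonomy of $\gamma$ has an isolated fixed point. So every leaf passing close enough to $\gamma$ accumulates on $X$. It follows that there are only finitely many minimal sets. Otherwise, a Hausdorff limit of distinct minimal sets would contain a minimal set $X$, contradicting this property.

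Choose nonnegative bump functions $\chi(y)$ and $\varphi(z)$ with small supports, equal to $1$ near $0$, and with $z\varphi'\le0$. Put $e=0$ if $p$ is odd and $e=1$ if $p$ is even. Replace $a$ by $a+\varepsilon z^e\varphi(z)\chi(y)\,dy$, with $\varepsilon>0$. By (5.1), $K$ increases by
$$\varepsilon\chi\,z^{p+e-1}\Big[\varphi\,\big((p-e)c+O(z)\big)-z\varphi'\,\big(c+O(z)\big)\Big]\,dx\wedge dy.$$
This is nonnegative. It is positive on $O\setminus\{z=0\}$, where $O=\{\chi\varphi>0\}$.

If $e=0$, the Legendrian lift of $\partial_y$ is transverse to $\{z=0\}$ in $O$. So the new fully foliated set misses $O$.

If $e=1$, then $X$ is a closed leaf. It remains a leaf, and it is the only leaf meeting $O$. It now has nontrivial linear holonomy, since $\chi(y)dy$ is dual to a nonzero multiple of $[\gamma]\ne0$. We then apply the case $p=1$ to it.

Do this in disjoint neighbourhoods of the finitely many minimal sets, with $\varepsilon$ arbitrarily small. The new fully foliated set is a compact union of leaves of $\xi$ that contains no minimal set. So it is empty, and (F1) applies. ∎

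## 6. Flat closed leaves

Let $\Phi$ be the union of the flat closed leaves of $\xi$.

### 6.1. Coordinates

**Lemma 6.1.** *The set $\Phi$ is compact. If $\Phi=M$, then $\xi$ is a fibration. Otherwise $\Phi$ is a finite disjoint union of compact sets $L\times Z$, each lying in the interior of a chart $L\times I$, where $L$ is a closed Riemannian surface and $I$ is a compact interval, such that:*

1. *$d^*(\lambda a_z)=0$ for all $z$, for a smooth positive function $\lambda$ on $L\times I$;*
2. *$Z$ is an open and closed subset of the set of levels along which $a$ vanishes to infinite order.*

*Proof.* We begin with Haefliger's compactness argument. Let $L_i$ be distinct closed leaves. Pass to a subsequence with a Hausdorff limit. This limit contains a minimal set $L$, and $L\ne M$.

No loop in $L$ has holonomy with an isolated fixed point, since a compact leaf $L_i\ne L$ cannot accumulate on $L$. So $L$ is a flat closed leaf. On one side of a transversal to $L$, take the point of $L_i$ nearest to $L$. For large $i$, this point is fixed by the holonomy of each generator of $\pi_1L$. Hence $L_i$ is a graph over $L$, and these graphs converge smoothly to $L$.

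Thus $\Phi$ is compact, and near each of its leaves it consists of graphs indexed by a closed subset of an interval. If $\Phi=M$, we have a fibration. Otherwise each component of $\Phi$ is a product $L\times[0,b]$, $b\ge0$, foliated by its levels. Extend this product to a neighbourhood. We may assume $a=\dot a=0$ on $L\times[0,b]$; for $b=0$ this uses flatness.

For $z$ near $[0,b]$, consider the equation
$$d^*\big(d\varphi+a(\,\cdot\,,z+\varphi)\big)=0$$
for a function $\varphi$ of mean zero on $L$. At $\varphi=0$ and $z\in[0,b]$, its linearization is the Laplacian. The implicit function theorem in Hölder spaces and elliptic regularity give a unique small solution $\varphi_z$, smooth in all variables. It satisfies $\varphi_z=\dot\varphi_z=0$ for $z\in[0,b]$.

Use $(x,z)\mapsto(x,z+\varphi_z(x))$ as a new chart. Then (1) holds with $\lambda=1+\dot\varphi_z$. Closed leaves near the component are graphs that solve the equation, so by uniqueness they are levels of the new chart.

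Suppose that $a$ had a nonzero leading term $a_*$ along a flat leaf of this chart. It would be exact, and would satisfy $d^*(\lambda a_*)=0$. Integration by parts would give $a_*=0$. So the flat leaves are exactly the levels along which $a$ vanishes to infinite order.

Choose the endpoints of $I$ not to be such levels. Then $\Phi\cap(L\times I)$ is open and closed in $\Phi$. Cover $\Phi$ by finitely many such sets and take successive differences. ∎

### 6.2. A model perturbation

In the next lemma the interval coordinate is $t$, and we omit the index of the sequence.

**Lemma 6.2.** *Consider a sequence of positive confoliations $\ker(dt+\sigma A)$ on $L\times[0,H]$, with $\sigma\to0^+$ and $H\to\infty$. Assume that:*

* *$A$ is bounded in every $C^j$ norm, and $\dot A\to0$ uniformly;*
* *$A_0$ and $A_H$ converge smoothly to nonzero closed forms $A_-$ and $A_+$;*
* *$d^*(\lambda_\pm A_\pm)=0$ for some smooth positive functions $\lambda_\pm$.*

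*Then, far enough along the sequence, there are families of 1-forms $B,Y$, bounded in every $C^j$ norm, and an open set $O$ with*
$$L\times(2,H-2)\subset O\subset L\times(0,H),$$
*such that $dt+\sigma A+\sigma B+\sigma^2Y$ is a positive contact form on $O$, and $B,Y$ vanish to infinite order outside $O$.*

*Proof.* Let $\omega$ be an area form on $L$ of total area $1$. Put $\psi(t)=\exp(t-1/t)$ for $t>0$, and $\psi(t)=0$ otherwise. Then $\psi'\ge\psi\ge0$.

*Step 1: annuli at the two ends.* The vector field dual to $\lambda_-A_-$ preserves the Riemannian area. By Poincaré recurrence it has a nonsingular recurrent orbit, and $A_-$ is positive along this orbit. Close the orbit at its first return to a small flow box. This gives a simple closed curve on which $A_-$ is positive.

Take coordinates $(x,y)$ on a thin annulus around this curve, with $A_-(\partial_x)>0$ and $dy\wedge dx>0$. Let $b_-=\chi(y)dy$, where $\chi\ge0$ is a bump function equal to $1$ near $0$. Since $A\to A_-$ uniformly for $t\in[0,6]$, we have there
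$$b_-\wedge A\ge c\chi\,\omega.\tag{6.1}$$
The substitution $t\mapsto H-t$, $A\mapsto-A$, with the orientation of $L$ reversed, exchanges the two ends. At the upper end it gives a closed form $b_+$, with bump function $\chi_+$, satisfying $-b_+\wedge A\ge c\chi_+\omega$. Neither $b_-$ nor $b_+$ is exact, because $\int b_\pm\wedge A_\pm\ne0$.

*Step 2: the family $B$.* Write $\Omega(b,b')=\int_Lb\wedge b'$. There is a smooth path $\beta_t$ of closed forms, with all derivatives bounded independently of $H$, such that:

* $\beta_t=\psi(t)b_-$ on $[0,5]$, and $\beta_t=\psi(H-t)b_+$ on $[H-5,H]$;
* $\Omega(\dot\beta,\beta)>0$ on $(5,H-5)$, with a uniform positive lower bound on $[6,H-6]$;
* $\beta_t$ and $\beta_{H-t}$ are independent of $H$ for $t\in[0,6]$.

To construct it, choose a closed form $b_0$ with $\Omega(b_0,b_-)\ne0$ and $\Omega(b_0,b_+)\ne0$. In a plane on which $\Omega$ is nondegenerate, the condition $\Omega(\dot\beta,\beta)>0$ says that $\beta$ turns around the origin in a fixed direction. Turn in the plane spanned by $b_-,b_0$ until the ray of $b_0$ is reached. Then turn in the plane spanned by $b_0,b_+$ until the ray of $b_+$ is reached. Insert as many full turns as the length $H$ requires. The corner can be smoothed, because the condition is open and is convex in $\dot\beta$.

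Put $B=R\beta$ for a large constant $R$, and
$$q(t)=\int_L\dot B\wedge(A+B)=R\,\Omega(\dot\beta,A)+R^2\,\Omega(\dot\beta,\beta).$$
The second term is nonnegative. By Step 1, the first is uniformly positive on $[3,5+\delta]$ and $[H-5-\delta,H-3]$, for some fixed $\delta>0$. Between these intervals the second term dominates if $R$ is large. Fix $R$ so that $q\ge c>0$ on $[3,H-3]$.

*Step 3: the family $Y$ near the ends.* For $t\in[0,5]$, (5.1) and (6.1) give
$$K(\sigma A+\sigma B)-K(\sigma A)=\sigma^2R\big(\psi'\,b_-\wedge A+\psi\,\dot A\wedge b_-\big)\ge c\sigma^2\psi'\chi\,\omega.\tag{6.2}$$

Choose a closed disc $\Delta\subset\{\chi=1\}$. The surface $L\setminus\operatorname{int}\Delta$ immerses in the plane. So there is a smooth map $(p_1,p_2):L\to[-2,-1]\times\mathbb R$ with $dp_1\wedge dp_2>0$ on $L\setminus\operatorname{int}\Delta$. Put
$$Y_-=\varepsilon\,\psi(t+p_1)\,dp_2.$$
Then $\dot Y_-\wedge Y_-=0$. By (5.1) and $\psi\le\psi'$, adding $\sigma^2Y_-$ to $\sigma(A+B)$ changes $K$ by
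$$\sigma^2\varepsilon\,\psi'(t+p_1)\,\big(dp_1\wedge dp_2+O(\sigma)\big).$$
Outside $\Delta$, this is positive wherever $t+p_1>0$. Over $\Delta$, it vanishes unless $t>1$, and there it is dominated by (6.2) for a small fixed $\varepsilon>0$.

So, for $t\le5$, the perturbed form is contact on
$$O_-=\{t>0,\ \chi>0\}\cup\{t+p_1>0\},$$
and the perturbation vanishes to infinite order outside $O_-$. The set $O_-$ contains all points with $t>2$. Moreover
$$dY_-+\dot B\wedge(A+B)\ge c\,\omega\qquad(3\le t\le5).$$
Construct $Y_+$ and $O_+$ symmetrically at the upper end.

*Step 4: the middle.* Use the Green operator of $L$ to solve
$$dY_0=q(t)\,\omega-\dot B\wedge(A+B),$$
with $Y_0$ bounded in every $C^j$ norm. Define $Y$ by passing from $Y_-$ to $Y_0$ on $[3,4]$, and from $Y_0$ to $Y_+$ on $[H-4,H-3]$, by convex combinations with coefficients depending only on $t$. Since $d$ involves no $t$-derivative,
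$$dY+\dot B\wedge(A+B)\ge c\,\omega\qquad(3\le t\le H-3).$$
On this range, (5.1) gives
$$K(\sigma A+\sigma B+\sigma^2Y)=K(\sigma A)+\sigma^2\big(dY+\dot B\wedge(A+B)+\dot A\wedge B\big)+O(\sigma^3).$$
This is positive, because $K(\sigma A)\ge0$, $\dot A\to0$ and $\sigma\to0$. Take $O=O_-\cup(L\times(2,H-2))\cup O_+$. ∎

### 6.3. Removing the flat leaves

We work at heights where a flat function almost dominates its derivatives. This idea goes back to Sergeraert [Se] and is also used in [BE].

**Proposition 6.3.** *If $\emptyset\ne\Phi\ne M$, then $\xi$ is a $C^\infty$ limit of positive confoliations that are contact somewhere and have no flat closed leaf.*

*Proof.* Fix $k\ge1$ and one of the sets $L\times Z$ of Lemma 6.1. For small $\eta>0$, consider the components $J$ of
$$\{z\in I:\|a_z\|_{L^2(L)}<\eta\}$$
that meet $Z$. There are finitely many, since $Z$ is compact.

As $\eta\to0$, their union shrinks to $Z$. Indeed, by Lemma 6.1(2), an interval that meets $Z$ and on which $a$ vanishes is contained in $Z$. So, for small $\eta$, each such component is an interval $J=(z_-,z_+)$ with $\|a_{z_\pm}\|_{L^2}=\eta$. Also, the regions $L\times J$ coming from different charts are disjoint.

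Let $z_*\in J\cap Z$. For every $j$ and every $\varepsilon>0$, we have, uniformly in $J$ and $z_*$,
$$|z_\pm-z_*|\ge c\,\eta^{\varepsilon},\qquad\|a\|_{C^j(L\times J)}\le C\eta^{1-\varepsilon}.\tag{6.3}$$
The first estimate follows from Taylor's formula at $z_*$. For the second, restrict $a$ to $[z_*,z_+]$ and extend it by zero to the left, to an interval of fixed length. The extension is smooth, each of its derivatives is uniformly bounded, and its $L^2$ norm is $O(\eta)$. The interpolation inequalities give the estimate. The interval $[z_-,z_*]$ is treated in the same way.

Now we use the sign of $K$. Since $K(a)\ge0$ and $\int_LK(a)=\int_L\dot a\wedge a$, for $z\in\overline J$ we have
$$\|da_z\|_{L^1}\le2\|\dot a_z\wedge a_z\|_{L^1}\le C\eta^{2-2\varepsilon}.$$
Interpolation on $L$ gives $\|da_z\|_{C^j(L)}\le C\eta^{3/2}$. By Lemma 6.1(1), the elliptic estimates for the operator $a\mapsto(da,d^*(\lambda a))$ then give
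$$\|a_z\|_{C^j(L)}\le C\eta\qquad(z\in\overline J).\tag{6.4}$$

Rescale by setting
$$w=\eta^{1/(2k)},\qquad z=z_-+wt,\qquad H=|J|/w,\qquad A=a/\eta,\qquad\sigma=\eta/w.$$
Then $\xi=\ker(dt+\sigma A)$.

Take any sequence of such intervals with $\eta\to0$. By (6.3) and (6.4), $A$ is bounded in every $C^j$ norm and $\dot A\to0$. The $t$-distance from $J\cap Z$ to the ends of $J$ tends to infinity. Also $dA\to0$, and $A_0,A_H$ have $L^2$ norm $1$. So a subsequence satisfies the hypotheses of Lemma 6.2. In the original coordinates, the perturbation given by that lemma has $C^k$ norm
$$O(\eta w^{-k})=O(\eta^{1/2}).$$

The sequence was arbitrary. Hence, given any tolerance, for small $\eta$ every $J$ admits a perturbation as in Lemma 6.2 within that $C^k$ tolerance, whose set $O$ contains $L\times(J\cap Z)$.

Perform all these perturbations. The resulting confoliation $\xi'$ is contact on an open set containing $\Phi$, and agrees with $\xi$ to infinite order outside that set. A flat closed leaf of $\xi'$ would therefore be a flat closed leaf of $\xi$ disjoint from $\Phi$. There is none. ∎

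### 6.4. Proof of Theorem A

The set of $C^\infty$ limits of positive contact structures is closed. So we may make finitely many successive, arbitrarily small perturbations of $\xi$.

If $\xi$ is a minimal foliation without holonomy, Corollary C lets us replace it by a fibration. The fibres are not spheres. Otherwise $\pi_1M$ would be cyclic, and $\xi$ itself would be a fibration, as in Section 4.

If $\xi$ is a fibration, its leaves are not spheres, by (F2). In a product region $L\times[0,1]$, replace $dz$ by $dz+\varepsilon\varphi(z)b$. Here $b$ is closed and not exact, and $\varphi$ is a nonzero bump function supported in $(0,1)$. The result is a foliation with both flat closed leaves and noncompact leaves, so $\emptyset\ne\Phi\ne M$.

If $\emptyset\ne\Phi\ne M$, apply Proposition 6.3.

In every case we have now reached a confoliation that has no flat closed leaf and is not a minimal foliation without holonomy. Proposition 5.1 completes the proof. ∎
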